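\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem*{convention}{Convention}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathrm D}
\newcommand{\du}{\mathsf D}
\newcommand{\RR}{\mathrm R}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\tn}{\mathrm t}
\newcommand{\fr}{\mathrm f}
\newcommand{\Osm}{\Omega^{\mathrm{sm}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
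\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Real intersection cohomology]{Self-dual t-structure and real intersection cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every real algebraic variety a self-dual complex of $\F_2$-sheaves which computes the cohomology of any small resolution and is the usual intersection complex on Witt spaces. This answers a question of Goresky and MacPherson. In answer to a question of Totaro, we prove that no non-zero Pontryagin number, not even the signature, is compatible with oriented small resolutions of real varieties.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a real algebraic variety of dimension $n$. If all its strata have even codimension, then its intersection complex $\IC_X$ with coefficients in $\F_2$ satisfies Poincar\'e duality and computes the cohomology of any small resolution. A stratum of odd codimension destroys both properties in general. Goresky and MacPherson asked whether the theory nevertheless has a self-dual generalization to all real varieties (\cite[Problem 7]{GM84}). Totaro returned to this problem in \cite{To02}. He also asked which characteristic numbers of oriented manifolds can be defined for singular real spaces, compatibly with small resolutions. This paper treats both questions.

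Our tool is Kashiwara's self-dual t-structure on real constructible sheaves (\cite{K16}), which is indexed by half-integers. Its heart $\A$ in degree $n/2$ is stable under duality. It is only quasi-abelian, however, and it has no self-dual intermediate extension functor. We use the following substitute. Call a complex \emph{thin} if its support has dimension less than $n$. Every object of $\A$ has a largest thin subobject and a largest thin quotient, and the first maps to the second. We truncate the direct image of the constant sheaf by a resolution, remove the kernel and the cokernel of this map, and discard the thin direct summands. The resulting complex $\I_X$ is independent of the resolution up to isomorphism, and it has the following properties (Theorem~\ref{th:main}).
\begin{enumerate}[(a)]
\item It is self-dual, and $\dim\Supp H^j(\I_X)\le n-2j$ for all $j$.
\item It is isomorphic to $\RR\pi_*\F_2$ for every small resolution $\pi$.
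\item It is isomorphic to $\IC_X$ if $X$ is a Witt space, for instance a complex variety.
\item Its formation commutes with restriction to Zariski open subsets, up to a thin direct summand.
\end{enumerate}
The thin summand in (d) cannot be avoided by any self-dual theory satisfying (c) (Theorem~\ref{th:nonlocal}).

There are three earlier approaches. Van Hamel \cite{vH03} obtained an ungraded theory from the complexification. McCrory and Parusi\'nski \cite{MP1} defined graded groups which extend the classical ones and have the small resolution property, but they showed in \cite{MP2} that duality fails for these groups. Theorem~\ref{th:nonlocal} uses their parity obstruction. The closest work is that of Hone \cite{Ho}, who applied the geometric extensions of \cite{McN,HW} to real varieties. The geometric extension is self-dual and satisfies (b), but it violates (c) already for the complex quadric cone (Example~\ref{ex:first}). We borrow from \cite{McN,HW} the use of the Krull--Schmidt theorem.

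Let us turn to the second question. Totaro proved that the quotient of the oriented bordism ring by real and complex flops is the image of the Ochanine elliptic genus, and he suggested that this genus should be defined for a large class of singular real spaces. We show that general small resolutions leave much less. \emph{Every oriented bordism invariant in positive dimension which is compatible with small resolutions of real varieties is a combination of Stiefel--Whitney numbers} (Theorem~\ref{th:numbers}). The Euler characteristic modulo $2$ is such an invariant, by (b). We do not determine the full list of Stiefel--Whitney numbers which survive.

In particular, the signature is not invariant: $\C\PP^2$ with its two orientations gives two compatibly oriented small resolutions of one variety. This example also shows that the signature of a non-Witt space can depend on the choice of a Lagrangian structure, contrary to the general statement in \cite{Ba06}. We express the discrepancy as the signature of a thin object of $\A$, and deduce a condition under which it vanishes (Proposition~\ref{prop:defect}).

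\medskip
Section~\ref{sec:heart} collects the properties of $\A$ that we need, and Section~\ref{sec:red} defines the reduction functor. The complex $\I_X$ is studied in Section~\ref{sec:mod2}. Section~\ref{sec:numbers} is devoted to characteristic numbers, and Section~\ref{sec:sign} to the signature.

\begin{convention}
Varieties are affine real algebraic varieties in the sense of \cite{BCR}; this includes real and complex projective varieties. They carry the Euclidean topology unless the word Zariski is used. Dimensions are real dimensions. Semialgebraic sets are locally compact, and stratifications are finite semialgebraic Whitney stratifications. The open and closed subsets to which we restrict sheaves are semialgebraic.
\end{convention}

\section{The heart of the self-dual t-structure}\label{sec:heart}

Fix a field $\kk$ and an integer $n\ge0$, and put $c=n/2$. Let $X$ be a semialgebraic set of dimension at most $n$. We write $\D(X)$ for the bounded derived category of sheaves of $\kk$-vector spaces whose cohomology sheaves are locally constant of finite rank along some stratification. Its morphism spaces are finite-dimensional and its idempotents split, so it is a Krull--Schmidt category. An object is \emph{thin} if its support has dimension less than $n$.

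Let $K\in\D(X)$ be constructible along a stratification with strata $i_S\colon S\to X$. For $a\in\frac12\Z$, set
\begin{equation}\label{eq:crit}
\begin{aligned}
K\in\D^{\le a}&\iff H^j(i_S^{-1}K)=0\ \text{ whenever } j+\tfrac12\dim S>a,\\
K\in\D^{\ge a}&\iff H^j(i_S^{!}K)=0\ \text{ whenever } j+\tfrac12\dim S<a.
\end{aligned}
\end{equation}
By \cite[Lemmas 5.3, 5.4 and Theorem 5.5]{K16}, these conditions are independent of the stratification and define a generalized t-structure. Thus $\Hom(\D^{\le a},\D^{\ge b})=0$ for $a<b$, and there are functorial distinguished triangles
$$\tau^{\le a}K\to K\to\tau^{\ge a+1/2}K\xrightarrow{+1}$$
with $\tau^{\le a}K\in\D^{\le a}$ and $\tau^{\ge a+1/2}K\in\D^{\ge a+1/2}$. The truncation functors commute with each other and with restriction to open subsets. They are built one stratum at a time, so they preserve constructibility along a given stratification.

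Let $\du K$ denote the Verdier dual of $K$ shifted by $[-n]$. The functor $\du$ exchanges $\D^{\le c+a}$ and $\D^{\ge c-a}$. Hence it preserves
$$\A=\A(X)=\D^{\le c}\cap\D^{\ge c}.$$
This category is quasi-abelian, and its short exact sequences are the distinguished triangles with all three terms in $\A$ (\cite[Lemma 4.3]{Br07}, \cite{Sch99}). For a morphism $f$ in $\A$ we have
$$\Ker f=\tau^{\le c}\bigl(\Cone(f)[-1]\bigr),\qquad \Coker f=\tau^{\ge c}\Cone(f).$$
Kernels are called strict monomorphisms, and cokernels strict epimorphisms. Both classes are closed under composition, and short exact sequences can be pulled back along any morphism.

\begin{lemma}\label{lem:hom}
Let $u\colon R\to P$ be a strict monomorphism and $v\colon P\to C$ a strict epimorphism in $\A$, with $vu=0$. Then there is an object $H(u,v)\in\A$ with short exact sequences
$$R\to\Ker v\to H(u,v),\qquad H(u,v)\to\Coker u\to C.$$
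It is functorial in $(u,v)$, and $\du H(u,v)\simeq H(\du v,\du u)$.
\end{lemma}

\begin{proof}
Apply the octahedral axiom to $R\to\Ker v\to P$. It gives an object $H$ and the two sequences as distinguished triangles. The first shows that $H\in\D^{\le c}$, and the second that $H\in\D^{\ge c}$. So $H$ is both the cokernel of $R\to\Ker v$ and the kernel of $\Coker u\to C$. The last assertions follow.
\end{proof}

\begin{lemma}\label{lem:res}
Let $i\colon Z\to X$ be a closed subset with complement $U$. Assume that $i^{-1}P\in\D^{\le a}$ and $i^!Q\in\D^{\ge b}$. Then
$$\Hom(P,Q)\to\Hom(P|_U,Q|_U)$$
is injective if $b>a$, and bijective if $b>a+1$.
\end{lemma}

\begin{proof}
In the usual long exact sequence, this map is preceded by $\Hom(i^{-1}P,i^!Q)$ and followed by $\Hom(i^{-1}P,i^!Q[1])$.
\end{proof}

\begin{lemma}\label{lem:thin}
Every $P\in\A$ fits into short exact sequences
$$P_\tn\to P\to P_\fr,\qquad P^\fr\to P\to P^\tn,$$
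where $P_\tn$ and $P^\tn$ are thin, and where
\begin{equation}\label{eq:free}
i^!P_\fr\in\D^{\ge c+1/2},\qquad i^{-1}P^\fr\in\D^{\le c-1/2}
\end{equation}
for every closed subset $i\colon Z\to X$ of dimension less than $n$. Every morphism from a thin object of $\A$ to $P$ factors uniquely through $P_\tn$, and dually for $P^\tn$. The two sequences are functorial and additive, commute with restriction to open subsets, and are exchanged by $\du$.
\end{lemma}

\begin{proof}
We construct the first sequence; the second is dual. Choose a closed subset $i_0\colon Z_0\to X$ of dimension less than $n$, whose complement $U$ is an $n$-manifold on which $P$ has locally constant cohomology. By \eqref{eq:crit}, $P|_U$ is a local system in degree $0$, and $i_0^!P\in\D^{\ge c}$. Put
$$P_\tn=i_{0*}\,\tau^{\le c}\,i_0^!P\in\A,\qquad P_\fr=\Cone(P_\tn\to P).$$
Then $P_\fr\in\D^{\le c}$ and $i_0^!P_\fr\in\D^{\ge c+1/2}$. If $S\subset U$ is a submanifold of dimension $d<n$, then $i_S^!P_\fr$ is concentrated in degree $n-d$, and $n-d+d/2\ge c+1/2$. Hence $P_\fr\in\A$, and \eqref{eq:free} holds for every $Z$.

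If $N\in\A$ is thin, \eqref{eq:free} gives $\Hom(N,P_\fr)=\Hom(N,P_\fr[-1])=0$. This proves the universal property, and hence functoriality. Compatibility with restriction is visible on the formula for $P_\tn$.
\end{proof}

We call $P\in\A$ \emph{minimal} if $P_\tn=0$ and $P^\tn=0$. Equivalently, both estimates \eqref{eq:free} hold for $P$ itself. A minimal object has no non-zero thin direct summand. Note also that $(P_\fr)_\tn=0$ and $(P^\fr)^\tn=0$ for every $P\in\A$.

\section{The reduction functor}\label{sec:red}

For $P\in\A$, let $\beta_P$ be the composition $P_\tn\to P\to P^\tn$. When $P$ is the direct image of the constant sheaf by a resolution, it plays the role of the intersection form on the exceptional locus.

\begin{definition}
We say that $P$ is \emph{reduced} if $\Ker\beta_P=0$ and $\Coker\beta_P=0$. For any $P\in\A$, consider
$$u\colon\Ker\beta_P\to P_\tn\to P,\qquad v\colon P\to P^\tn\to\Coker\beta_P.$$
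These satisfy the hypotheses of Lemma~\ref{lem:hom}. We set $\red P=H(u,v)$.
\end{definition}

Minimal objects and thin objects of $\A$ are reduced. Since $\A$ is not abelian, $\beta_P$ need not be an isomorphism when $P$ is reduced.

\begin{prop}\label{prop:red}
The assignment $\red$ is an additive functor. It commutes with $\du$ and with restriction to open subsets, and it does not change reduced objects. Moreover, $\red P$ is reduced for every $P\in\A$.
\end{prop}

\begin{proof}
All the assertions but the last follow from Lemmas~\ref{lem:hom} and~\ref{lem:thin}. Put $R=\Ker\beta_P$, $P'=\Ker v$ and $H=\red P$. By duality, it is enough to prove that $N=\Ker\beta_H$ vanishes. The object $N$ is thin, and the monomorphism $N\to H$ is annihilated by every morphism from $H$ to a thin object of $\A$.

Let $J$ be the kernel of $P^\tn\to\Coker\beta_P$. The composition $P'\to P\to P^\tn$ factors through $J$ and vanishes on $R$. It therefore induces a morphism $H\to J$. Since $J$ is thin, $N\to H\to J$ is zero.

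Pull back the sequence $R\to P'\to H$ along $N\to H$. We get a short exact sequence $R\to\widetilde N\to N$, so $\widetilde N$ is thin. The morphism $\widetilde N\to P$ factors through $P_\tn$, and we have just seen that its composition with $P\to P^\tn$ is zero. Hence it factors through $R$. As $P'\to P$ is a monomorphism, $\widetilde N\to P'$ factors through $R$ too. Therefore $\widetilde N\to N\to H$ is zero. The first arrow is an epimorphism and the second a monomorphism, so $N=0$.
\end{proof}

\begin{lemma}\label{lem:min}
If $P$ is reduced, then $P^\fr$ and $P_\fr$ are minimal.
\end{lemma}

\begin{proof}
We know that $(P^\fr)^\tn=0$. Let $N\to P^\fr$ be a morphism from a thin object of $\A$. The composition $N\to P$ factors through a morphism $N\to P_\tn$ annihilated by $\beta_P$, so it is zero. Since $P^\fr\to P$ is a monomorphism, $N\to P^\fr$ is zero. Hence $(P^\fr)_\tn=0$. The case of $P_\fr$ is dual.
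\end{proof}

We now define
\begin{equation}\label{eq:Phi}
\Phi=\red\circ\,\tau^{\le c}\circ\tau^{\ge c}\colon\D(X)\to\A.
\end{equation}
This additive functor takes reduced values, preserves thin objects, and commutes with restriction to open subsets. It commutes with $\du$, because $\du$ exchanges the two truncations and they commute with each other.

By the Krull--Schmidt theorem, every $K\in\D(X)$ is the direct sum of a thin object and an object $K_{\rm e}$ with no non-zero thin direct summand. We call $K_{\rm e}$ the \emph{essential part} of $K$. It is well defined up to isomorphism. A morphism is a \emph{generic isomorphism} if its cone is thin. The next lemma is the argument of \cite{McN,HW}.

\begin{lemma}\label{lem:fit}
If there are generic isomorphisms $K\to K'$ and $K'\to K$, then $K_{\rm e}\simeq K'_{\rm e}$.
\end{lemma}

\begin{proof}
The components $f\colon K_{\rm e}\to K'_{\rm e}$ and $g\colon K'_{\rm e}\to K_{\rm e}$ are again generic isomorphisms. By Fitting's lemma, $K_{\rm e}$ is the sum of an object on which $gf$ is invertible and an object on which $gf$ is nilpotent. The second is thin, hence zero. So $gf$ is invertible, and likewise $fg$.
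\end{proof}

\section{Self-dual intersection complex: coefficients modulo two}\label{sec:mod2}

\subsection{Construction}
In this section $\kk=\F_2$. Let $X$ be a variety of dimension $n$.

A \emph{resolution} is a proper regular map $\pi\colon Y\to X$, with $Y$ nonsingular of pure dimension $n$, which is biregular over the complement of a Zariski closed subset $Z$ such that $\dim Z<n$ and $\dim\pi^{-1}(Z)<n$. Resolutions exist by \cite{Hi64}. As usual in real geometry, they may miss parts of $X$ of smaller dimension. A resolution is \emph{small} if
\begin{equation}\label{eq:small}
\dim\{x\in X\mid\dim\pi^{-1}(x)\ge j\}<n-2j\qquad\text{for all }j>0.
\end{equation}
Put $K_\pi=\RR\pi_*\kk_Y$. Poincar\'e duality modulo $2$ gives $\du K_\pi\simeq K_\pi$.

Let $V$ be a stratified semialgebraic set of dimension $n$, and let $U$ be the union of its strata of dimension $n$. We say that $V$ is a \emph{Witt space} if $U$ is dense, no stratum has codimension one, and the intersection complexes of lower and upper middle perversity coincide (\cite{Si83,GM83}). This holds if all the strata have even codimension. We write $\IC_V$ for the common complex, normalized by $\IC_V|_U=\kk_U$.

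\begin{definition}
We denote by $\I_X$ the essential part of $\Phi(K_\pi)$.
\end{definition}

\begin{theorem}\label{th:main}
The isomorphism class of $\I_X$ does not depend on the resolution. It has the following properties.
\begin{enumerate}[\rm(a)]
\item $\I_X\in\A$ and $\du\I_X\simeq\I_X$. In particular, $H^j(X;\I_X)$ and $H_c^{n-j}(X;\I_X)$ are dual finite-dimensional vector spaces.
\item $\I_X\simeq\RR\pi_*\F_2$ for every small resolution $\pi$.
\item If $X$ is a Witt space, then $\I_X\simeq\IC_X$. More generally, if an open subset $V\subset X$ is a Witt space of dimension $n$, then $\I_X|_V$ is the direct sum of $\IC_V$ and a thin object.
\item If $V\subset X$ is Zariski open of dimension $n$, then $\I_X|_V$ is the direct sum of $\I_V$ and a thin object.
\end{enumerate}
\end{theorem}

Part (c) rests on the following lemma.

\begin{lemma}\label{lem:witt}
Let $V$ and $U$ be as above, with $V$ a Witt space. Let $P\in\A(V)$ be reduced, and assume that $P|_U$ is the sum of $\kk_U$ and a thin object. Then $\IC_V$ is minimal, and $P$ is the sum of $\IC_V$ and a thin object.
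\end{lemma}

\begin{proof}
Let $S$ be a stratum of codimension $r>0$. We use the axioms of \cite{GM83}. The lower middle perversity shows that $i_S^{-1}\IC_V$ lies in degrees at most $r/2-1$. The upper one shows that $i_S^!\IC_V$ lies in degrees at least $r/2+1$. If $i$ is the inclusion of $V\setminus U$, this means
\begin{equation}\label{eq:IC}
i^{-1}\IC_V\in\D^{\le c-1},\qquad i^!\IC_V\in\D^{\ge c+1}.
\end{equation}
In particular, $\IC_V$ is a minimal object of $\A$.

Over $U$, both $P^\fr$ and $P_\fr$ are identified with $\kk_U$, and the composition $P^\fr\to P\to P_\fr$ with the identity. By Lemma~\ref{lem:min}, we have $i^!P^\fr\in\D^{\ge c+1/2}$ and $i^{-1}P_\fr\in\D^{\le c-1/2}$. In view of \eqref{eq:IC} and Lemma~\ref{lem:res}, the identity of $\kk_U$ extends to morphisms $\IC_V\to P^\fr$ and $P_\fr\to\IC_V$. The composition
$$\IC_V\to P^\fr\to P\to P_\fr\to\IC_V$$
is the identity over $U$, hence everywhere by the same lemma. So $\IC_V$ is a direct summand of $P$. Its complement is thin, since $P$ has generic rank one.
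\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\pi_1$ and $\pi_2$ be two resolutions, both biregular over $X\setminus Z$. Resolve the Zariski closure of the diagonal copy of $X\setminus Z$ in $Y_1\times Y_2$. We obtain an $n$-manifold $Y_3$ and proper maps $p_k\colon Y_3\to Y_k$ with $\pi_1p_1=\pi_2p_2$. After enlarging $Z$, they are homeomorphisms over $X\setminus Z$.

The adjunction morphisms $\kk_{Y_k}\to\RR p_{k*}\kk_{Y_3}$ and their duals give generic isomorphisms $K_{\pi_1}\to K_{\pi_2}$ and $K_{\pi_2}\to K_{\pi_1}$. The functor $\Phi$ commutes with restriction to open subsets, so it preserves generic isomorphisms. By Lemma~\ref{lem:fit}, $\Phi(K_{\pi_1})$ and $\Phi(K_{\pi_2})$ have isomorphic essential parts.

\smallskip\noindent
(a) We have $\du\Phi(K_\pi)\simeq\Phi(\du K_\pi)\simeq\Phi(K_\pi)$. Since $\du$ preserves thin objects, the essential part is also self-dual.

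\smallskip\noindent
(b) The stalk of $H^j(K_\pi)$ at $x$ vanishes if $j>\dim\pi^{-1}(x)$. Hence \eqref{eq:small} gives $K_\pi\in\D^{\le c}$, and $i^{-1}K_\pi\in\D^{\le c-1/2}$ for every closed subset $i\colon Z\to X$ of dimension less than $n$. The dual estimates follow from $\du K_\pi\simeq K_\pi$. Thus $K_\pi$ is a minimal object of $\A$, and $K_\pi=\Phi(K_\pi)=\I_X$.

\smallskip\noindent
(c) Let $U$ be the union of the $n$-dimensional strata of $V$. Composing the adjunction morphism with its dual, we get $\kk_U\to K_\pi|_U\to\kk_U$. This composition is invertible over a dense open subset of $U$, hence over $U$. So $K_\pi|_U$ is the sum of $\kk_U$ and a thin object, and the same is true of $\Phi(K_\pi)|_U$. By Lemma~\ref{lem:witt}, the essential part of $\Phi(K_\pi)|_V$ is $\IC_V$. It is also the essential part of $\I_X|_V$.

\smallskip\noindent
(d) The map $\pi^{-1}(V)\to V$ is a resolution. Hence the essential part of $\Phi(K_\pi)|_V$, which is that of $\I_X|_V$, is $\I_V$.
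\end{proof}

\begin{example}\label{ex:first}
(i) Let $X$ be the cone $x^2+y^2+z^2=0$ in $\C^3$, and $\pi$ its minimal resolution. Then $P=K_\pi$ belongs to $\A$. The objects $P_\tn$ and $P^\tn$ are skyscrapers of rank one, and $\beta_P$ is the self-intersection number $-2=0$ of the exceptional curve. So $P$ has no thin summand, and it is the geometric extension of \cite{HW}. It is not $\IC_X$. Reduction removes both skyscrapers and yields $\IC_X$.

(ii) Assume that $n=2m+1$ and that $X$ is nonsingular of dimension $n$ outside a finite set. Choose $\pi$ to be biregular outside this set. No non-zero object of $\A$ is supported at a point, so $\I_X=\tau^{\ge c}\tau^{\le c}K_\pi$. Let $L$ be the link of a singular point $x$. The stalk of $H^j(\I_X)$ at $x$ is $H^j(L)$ for $j<m$, and zero for $j>m$. For $j=m$, it is the image of $H^m(\pi^{-1}(x))\to H^m(L)$.
\end{example}

\subsection{Failure of strict locality}
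The next theorem shows that no self-dual theory can both extend the classical one and commute exactly with restriction to Zariski open subsets. The parity argument is that of \cite{MP2}; we give an explicit example for completeness.

\begin{theorem}\label{th:nonlocal}
There exist a variety $X$ of dimension $3$ and a finite subset $\Sigma\subset X$ with the following properties. The variety $X\setminus\Sigma$ is a Witt space with strata of codimension $0$ and $2$, and $\IC_{X\setminus\Sigma}$ is not the restriction of any $F\in\D(X)$ with $\du F\simeq F$.
\end{theorem}

\begin{proof}
For $p=(x,y,z)$ and $t\in\R$, consider the quadratic forms
$$q(p)=x^2+y^2-z^2,\qquad q_t(p)=x\bigl(x+(1-t)z\bigr)-y^2.$$
Regard them as linear forms in the symmetric matrix $pp^{T}$. Let $X$ be the set of pairs $(M,t)$, where $M$ is a real symmetric $3\times3$ matrix of rank at most one and $(\tr M)^3=q(M)q_t(M)$. Define $\pi\colon\R\PP^2\times\R\to X$ by
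$$\pi([p],t)=\bigl(q(p)q_t(p)\,pp^T,\ t\bigr)\qquad(|p|=1).$$
This map is proper and surjective. It contracts the curve $E_t=\{qq_t=0\}$ to $(0,t)$, and it is biregular over the complement of the line $S=\{M=0\}$. Choose a finite set $\Sigma\subset S$ containing $o=(0,0)$ such that $X\setminus S$, $S\setminus\Sigma$ and $\Sigma$ form a stratification.

For small $t\ne0$, the two conics are smooth and transverse, so the family $E_t$ is locally topologically trivial. The stalk of $\IC_{X\setminus\Sigma}$ at $(0,t)$ is then concentrated in degree $0$. Its dimension is the number $\ell(t)$ of ends of $\R\PP^2\setminus E_t$.

In the chart $z=1$, the conics are the unit circle and a hyperbola with vertices $(0,0)$ and $(t-1,0)$. Suppose that $t>0$. Then each branch meets the circle twice, so $E_t$ is a connected graph of Euler characteristic $-4$. It contains a one-sided loop, which follows the hyperbola once through infinity and returns along the circle. Its complement therefore consists of five discs, and $\ell(t)=5$. Suppose that $t<0$. Then only one branch meets the circle, and $E_t$ is a connected graph of Euler characteristic $-2$. It misses the projective line $x=(-1+t/2)z$. Its complement consists of three discs and a M\"obius band, and $\ell(t)=4$.

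Now let $F$ be a self-dual extension, and $L$ the link of $o$. The stalk and the costalk of $F$ at $o$ have the same total dimension, so $\chi(L;F)$ is even. On the other hand, $L$ meets $S$ in two points, whence
$$\chi(L;F)=\chi(L)+(5-1)+(4-1).$$
The link of a point in a real variety has even Euler characteristic (\cite{Su71}). This is a contradiction.
\end{proof}

\section{Characteristic numbers: oriented case}\label{sec:numbers}

Let $\Omega_n$ be the oriented bordism group. Consider two small resolutions $Y_1$ and $Y_2$ of one variety $X$ of dimension $n$, with $Y_1$ and $Y_2$ compact and oriented. We call them \emph{compatible} if their orientations agree outside a subvariety of $X$ of smaller dimension. Let $\Osm_n\subset\Omega_n$ be the subgroup generated by the differences $[Y_1]-[Y_2]$ of compatible small resolutions. A characteristic number which can be defined for singular varieties, compatibly with small resolutions, must vanish on $\Osm_n$.

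\begin{theorem}\label{th:numbers}
We have $2\Omega_n\subset\Osm_n$ for every $n>0$. Consequently, every homomorphism from $\Omega_n$ to an abelian group which vanishes on $\Osm_n$ is a combination of Stiefel--Whitney numbers, with coefficients killed by $2$. In particular, no non-zero rational combination of Pontryagin numbers vanishes on $\Osm_n$.
\end{theorem}

The proof produces singular varieties which have an orientation-reversing symmetry that does not lift to their small resolution.

\begin{prop}\label{prop:flop}
Let $B$ be a connected smooth complex projective variety, and $W\subset B\times\C^r$ an algebraic subbundle. Let $Y=\PP(\C^2\oplus W)$ be the bundle of complex lines, and $n=\dim Y$. Then $Y$ with its two orientations gives two compatible small resolutions of one variety. Hence $2[Y]\in\Osm_n$.
\end{prop}

\begin{proof}
Write a point of $Y$ as $(b,[z_0:z_1:v])$, with $v\in W_b$ and $|z_0|^2+|z_1|^2+|v|^2=1$. Define
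\begin{equation}\label{eq:pi}
\pi(b,[z_0:z_1:v])=\bigl(b,\ |z_0|^2,\ |z_1|^2,\ vv^*,\ \bar z_0v,\ \bar z_0z_1\bigr).
\end{equation}
This is a regular map of real varieties, with values in the product of $B$ and a real vector space. Denote the coordinates $|z_0|^2$, $\bar z_0v$ and $\bar z_0z_1$ of the target by $t_0$, $u$ and $w$. Let $X$ be the Zariski closure of $\pi(Y)$, and put
$$Z=X\cap\{t_0=0\},\qquad D=\pi^{-1}(Z)=\{z_0=0\}.$$

On $\{t_0\ne0\}$ we have the regular map $\rho=(b,[t_0:w:u])$, and $\rho\pi$ is the identity of $Y\setminus D$. The set $\pi(Y\setminus D)$ is cut out in $\{t_0\ne0\}$ by the conditions $\rho(\xi)\in Y$ and $\pi\rho(\xi)=\xi$. It is thus Zariski closed there, and it equals $X\setminus Z$. Since $Y$ is irreducible, $X$ is irreducible of dimension $n$, and $\dim Z<n$. So $\pi$ is a resolution.

On $D$, the map $\pi$ records only $b$, $|z_1|^2$ and $vv^*$. Its fiber is a circle if $z_1\neq0$ and $v\ne0$, and a point otherwise. As $\dim D=n-2$, the circles lie over a set of dimension at most $n-3$. Hence $\pi$ is small.

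Let $\kappa$ be the involution of the target which replaces $w$ by $\bar w$ and fixes the other coordinates. The open set $Y\setminus D$ is the total space of $\C\oplus W$, with coordinates $z_1/z_0$ and $v/z_0$. Let $\phi$ be its involution which conjugates $z_1/z_0$ and fixes $b$ and $v/z_0$. Formula \eqref{eq:pi} gives $\kappa\pi=\pi\phi$ on $Y\setminus D$. Therefore $\kappa$ preserves $X$, and $\kappa\pi$ is a second small resolution. Since $\phi$ reverses the orientation, $\pi\colon Y\to X$ and $\kappa\pi\colon-Y\to X$ are compatible.
\end{proof}

The variety $X$ can be made compact, by taking the Zariski closure in the product of $B$ and a real projective space.

\begin{proof}[Proof of Theorem~\ref{th:numbers}]
We use the following theorems of Milnor, Novikov, Wall and Rokhlin; see \cite[Chapter IX]{St68}.
\begin{enumerate}[(i)]
\item The torsion of $\Omega_*$ is killed by $2$.
\item Modulo torsion, $\Omega_*$ is a polynomial ring with one generator in dimension $2m$ for each even $m>0$. A class is such a generator if its Milnor number $s_m$ equals $g_m=\gcd\bigl\{\binom{m+1}{i}\mid1\le i\le m\bigr\}$. For a complex manifold, $s_m$ is the integral of the sum of the $m$-th powers of the Chern roots.
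\item The Stiefel--Whitney numbers of a class in $\Omega_n$ all vanish if and only if the class lies in $2\Omega_n$.
\end{enumerate}

Fix an even $m>0$. For $0\le i\le m-2$, let
$$Y_i=\PP\bigl(\mathcal O^{\oplus(m-i)}\oplus\mathcal O(-1)\bigr)\to\C\PP^i.$$
This complex manifold has complex dimension $m$, and it is of the form considered in Proposition~\ref{prop:flop}. Let $x$ be the hyperplane class of the base and $y=c_1(\mathcal O_{Y_i}(1))$. The stable Chern roots are $x$ repeated $i+1$ times, $y$ repeated $m-i$ times, and $y-x$. The relations $x^{i+1}=0$ and $y^{m-i}(y-x)=0$ show that $\int x^ay^{m-a}$ is $1$ for $a\le i$ and $0$ for $a>i$. Hence
$$s_m(Y_i)=a_i,\qquad\text{where}\quad a_i=m-i+(-1)^i\binom{m-1}{i}.$$
Define $a_{m-1}$ and $a_m$ by the same formula; both are zero because $m$ is even. We have
$$a_0=m+1,\qquad a_i-2a_{i-1}+a_{i-2}=(-1)^i\binom{m+1}{i}\quad(2\le i\le m).$$
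So $g_m$ is an integral combination of $a_0,\dots,a_{m-2}$. By (ii), the classes $[Y_i]$, for all $m$ and $i$, generate the ring $\Omega_*$ modulo torsion.

A non-empty product of such manifolds is again of the form considered in Proposition~\ref{prop:flop}: absorb all factors but one into $B$. Thus twice its class lies in $\Osm_*$. Together with (i), this gives $2\Omega_n\subset\Osm_n$ for $n>0$. By (iii), $\Omega_n/2\Omega_n$ is a finite $\F_2$-vector space whose dual is spanned by the Stiefel--Whitney numbers. The remaining assertions follow.
\end{proof}

\section{Signature of self-dual extensions}\label{sec:sign}

In this section $\kk=\R$, and $n$ is divisible by $4$. Let $X$ be a compact stratified semialgebraic set of dimension $n$. Let $j\colon U\to X$ be the union of the strata of dimension $n$, and fix an orientation of $U$.

A \emph{self-dual extension} is a minimal object $K\in\A$, constructible along the given stratification, together with an identification $K|_U=\kk_U$ and an isomorphism $\psi\colon K\to\du K$ extending the orientation. By Lemma~\ref{lem:res}, $\psi$ is unique and symmetric. For a pseudomanifold, these are up to shift the complexes which Banagl \cite{Ba02} classifies by Lagrangian structures. For any $E\in\A$ with a symmetric isomorphism $E\to\du E$, we write $\sigma(E)$ for the signature of the induced form on $H^{n/2}(X;E)$.

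\begin{prop}\label{prop:defect}
Let $K_1$ and $K_2$ be self-dual extensions. There is a thin object $M\in\A$ with a symmetric isomorphism $M\to\du M$ such that
$$\sigma(K_1)-\sigma(K_2)=\sigma(M).$$
Every stratum which is open in $\Supp M$ has even codimension and lies in the closure of a stratum of odd codimension. In particular, $\sigma(K_1)=\sigma(K_2)$ if no stratum of even codimension lies in the closure of a stratum of odd codimension.
\end{prop}

\begin{proof}
Give $E=K_1\oplus K_2$ the form $\psi_1\oplus(-\psi_2)$. The object $G=\tau^{\le c}\RR j_*\kk_U$ belongs to $\A$, and the difference map $\kk_U^2\to\kk_U$ induces a morphism $E\to G$. Put $J=\Ker(E\to G)^\fr$. Then $u\colon J\to E$ is a strict monomorphism, and $J|_U$ is the diagonal.

Let $v\colon E\simeq\du E\to\du J$ be the transpose of $u$. The composition $vu$ vanishes over $U$. By \eqref{eq:free} and Lemma~\ref{lem:res}, it vanishes. Put $M=H(u,v)$. This object is thin, because the diagonal is Lagrangian over $U$.

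By sublagrangian reduction in an exact category with duality (\cite[\S1.1]{Bal}), $M$ inherits a non-degenerate symmetric form. Moreover, $E'=E\oplus M$, with the opposite form on $M$, fits into a self-dual exact sequence $\Lambda\to E'\to\du\Lambda$, where $\Lambda=\Ker v$. The image of $H^{n/2}(X;\Lambda)$ in $H^{n/2}(X;E')$ is then its own orthogonal. Hence $\sigma(E)=\sigma(M)$.

The object $M$ is constructible along the given stratification. If a stratum $S$ is open in $\Supp M$, then \eqref{eq:crit} shows that $M|_S$ is concentrated in degree $c-\frac12\dim S$. So $S$ has even codimension.

It remains to see that $M$ vanishes on the complement $V$ of the closure of the strata of odd codimension. On $V$, parity improves the estimates \eqref{eq:free} for $K_1$ and $K_2$ along $V\setminus U$ to those of \eqref{eq:IC}. By Lemma~\ref{lem:res}, the identity of $\kk_U$ extends to an isometry $K_1|_V\simeq K_2|_V$. The morphism $K_1\to G$ is a monomorphism, since its kernel is thin and $K_1$ is minimal. So $J|_V$ is the diagonal copy of $K_1|_V$, and $M|_V=0$.
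\end{proof}

The hypothesis in the last assertion cannot be dropped.

\begin{example}
Take $B$ to be a point and $W=\C$ in Proposition~\ref{prop:flop}. The image of $\pi$ is
$$X_0=\Bigl\{(t,w)\in\R_{\ge0}^3\times\C^2\ \Big|\ \textstyle\sum t_k=1,\ |w_1|^2=t_0t_1,\ |w_2|^2=t_0t_2\Bigr\},$$
where $t_k=|z_k|^2$ and $w_k=\bar z_0z_k$. The map $\pi\colon\C\PP^2\to X_0$ is a homeomorphism over $U=\C^2$, and it collapses the line at infinity onto an interval by the height function. Thus $X_0$ is a compact oriented pseudomanifold. Its strata are $U$, the open interval, whose link is a torus, and the two end points.

Let $\kappa$ conjugate $w_1$. The maps $\pi\colon\C\PP^2\to X_0$ and $\kappa\pi\colon-\C\PP^2\to X_0$ satisfy \eqref{eq:small} and induce the same orientation on $U$. The direct images $K_1$ and $K_2$ of the constant sheaf are therefore self-dual extensions. They correspond to the circles of slopes $1$ and $-1$ in the torus. We have
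$$\sigma(K_1)=1,\qquad\sigma(K_2)=-1.$$
Hence the signature depends on the Lagrangian structure, and the independence statement of \cite{Ba06} needs an additional hypothesis. Here the object $M$ of Proposition~\ref{prop:defect} is supported at the two end points and has signature $2$. Modulo $2$, the two circles define the same Lagrangian, as Theorem~\ref{th:main}\,(b) requires.
\end{example}

\begin{thebibliography}{99}

\bibitem{Bal} P. Balmer, \emph{Witt groups}, in: Handbook of K-theory, Springer, 2005.

\bibitem{Ba02} M. Banagl, \emph{Extending intersection homology type invariants to non-Witt spaces}, Mem. Amer. Math. Soc. \textbf{160} (2002).

\bibitem{Ba06} M. Banagl, \emph{The L-class of non-Witt spaces}, Ann. of Math. \textbf{163} (2006), 743--766.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{Br07} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. \textbf{166} (2007), 317--345.

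\bibitem{GM83} M. Goresky and R. MacPherson, \emph{Intersection homology II}, Invent. Math. \textbf{72} (1983), 77--129.

\bibitem{GM84} M. Goresky and R. MacPherson, \emph{Problems and bibliography on intersection homology}, in: A. Borel et al., Intersection cohomology, Progr. Math. \textbf{50}, Birkh\"auser, 1984.

\bibitem{vH03} J. van Hamel, \emph{Towards an intersection homology theory for real algebraic varieties}, Int. Math. Res. Not. (2003).

\bibitem{Hi64} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. \textbf{79} (1964), 109--326.

\bibitem{Ho} C. Hone, Ph.D. thesis, University of Sydney.

\bibitem{HW} C. Hone and G. Williamson, \emph{Geometric extensions}, preprint, 2023.

\bibitem{K16} M. Kashiwara, \emph{Self-dual t-structure}, arXiv:1507.03384.

\bibitem{MP1} C. McCrory and A. Parusi\'nski, \emph{Real intersection homology}, Topology Appl. (2018).

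\bibitem{MP2} C. McCrory and A. Parusi\'nski, \emph{Real intersection homology II: a local duality obstruction}, preprint.

\bibitem{McN} P. J. McNamara, \emph{Non-perverse parity sheaves on the flag variety}, preprint, 2018.

\bibitem{Sch99} J.-P. Schneiders, \emph{Quasi-abelian categories and sheaves}, M\'em. Soc. Math. Fr. \textbf{76} (1999).

\bibitem{Si83} P. Siegel, \emph{Witt spaces: a geometric cycle theory for KO-homology at odd primes}, Amer. J. Math. \textbf{105} (1983), 1067--1105.

\bibitem{St68} R. Stong, \emph{Notes on cobordism theory}, Princeton University Press, 1968.

\bibitem{Su71} D. Sullivan, \emph{Combinatorial invariants of analytic spaces}, in: Lecture Notes in Math. \textbf{192}, Springer, 1971, 165--168.

\bibitem{To02} B. Totaro, \emph{Topology of singular algebraic varieties}, Proceedings of the International Congress of Mathematicians (Beijing, 2002), Vol.~II, 533--541.

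\end{thebibliography}

\end{document}
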